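\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\He}{He}

\title[Local Failure of Multiplicity One]{On the Local Failure of Multiplicity One for Embedded Mean Curvature Flows with Integral Mean Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n\ge2$ and $k\ge2$, we construct a smooth, properly embedded mean curvature flow in a slab of $\R^{n+1}$ which converges in finite time to a hyperplane with multiplicity $k$.
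Every point of the limit is singular, and every tangent flow has multiplicity $k$.
Thus the local form of the multiplicity one conjecture is false, already in $\R^3$.
The flows have $H\in L^\infty L^p_{loc}$ for every $p<\infty$.
They also yield integral Brakke flows whose curvature is unbounded near every point of a set of positive space-time measure.
The main tool is a desingularization theorem, which approximates transversely crossing flows by embedded flows with uniformly bounded mean curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t^n\subset\R^{n+1}$ is a mean curvature flow if its normal velocity is the mean curvature vector.
When such a flow becomes singular, its parabolic rescalings about the singular point subconverge to a self-similar \emph{tangent flow}.
The convergence is in the sense of measures, so several sheets may merge and give the limit higher multiplicity.
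Ilmanen \cite{Ilm95} conjectured that embeddedness prevents this.
For closed embedded surfaces in $\R^3$, Li and Wang \cite{LW19} ruled out higher multiplicity when the mean curvature $H$ is bounded, and deduced that $H$ blows up at the first singular time.
Bamler and Kleiner \cite{BK23} then proved the conjecture for closed surfaces in $\R^3$.
For $n\ge3$ it is known under additional hypotheses, such as the bound on $\int|A|^n$ in \cite{HW26}.

The regularity theory that takes multiplicity one as its input is local.
Brakke's theorem \cite{Bra78,KT14}, and its form at the first singular time \cite[Theorem 5.3]{Eck04}, apply to flows in an open set under a unit density hypothesis.
Stolarski \cite{Sto23} works in an open set with flows satisfying $H\in L^\infty L^p_{loc}$ for some $p>n$, and shows that their tangent flows are static cones.
For $p=\infty$ he proves uniqueness at regular cones \emph{of multiplicity one}.
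He also observes that the singular set of a time-slice is $\cl H^n$-null if the slice has \emph{unit density}.
One would like to obtain these hypotheses from embeddedness, and the Harnack inequality does keep disjoint graphical sheets apart.
Our main result shows that this is impossible, even in $\R^3$ and even under every finite $L^p$ bound on $H$.

Put
$$U=\{X\in\R^{n+1}:|X_1|<1\},\qquad \Pi=U\cap\{X_{n+1}=0\}.$$
A \emph{smooth, properly embedded flow in $U$} is one whose space-time track is a smooth, properly embedded hypersurface transverse to the time-slices.
As usual in the local theory, nothing is prescribed on $\partial U$.

\begin{thm}\label{main 1}
Let $n\ge2$ and $k\ge2$.
There is a smooth, properly embedded mean curvature flow $(M_t)_{t\in(0,1)}$ in $U$ with locally uniformly bounded areas such that:
\begin{enumerate}
\item $H\in L^\infty L^p_{loc}(U\times(0,1))$ for every $p<\infty$;
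\item $\cl H^n\mres M_t\rightharpoonup k\,\cl H^n\mres\Pi$ as $t\nearrow1$, and at every point of $\Pi\times\{1\}$ the tangent flow is the static hyperplane with multiplicity $k$;
\item $|A|$ is unbounded in every neighborhood of every point of $\Pi\times\{1\}$.
\end{enumerate}
Given any continuous increasing $\Psi:[0,\infty)\to[0,\infty)$, we can also arrange that $\sup_t\int_{M_t\cap K}\Psi(|H|)<\infty$ for all compact $K\subset U$.
\end{thm}

In particular, no integral bound on $H$ yields a local extension theorem, or even makes the first singular set $\cl H^n$-null.
By \cite{Eck13}, a space-time $L^2$ bound on $A$ does make it null.
The collapse can also be repeated on a large set of times.

\begin{thm}\label{main 2}
Let $n,k\ge2$, and let $\cl T\subset[0,1]$ be a closed, nowhere dense set containing $0$ and $1$.
There is an integral $n$-Brakke flow $(\mu_t)_{t\in[0,1]}$ in $U$ with the following properties.
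It satisfies Brakke's inequality with equality, and has locally uniformly bounded areas and $H\in L^\infty L^p_{loc}$ for every $p<\infty$.
For $t\notin\cl T$ it is a smooth, properly embedded flow of multiplicity one.
For $t\in\cl T$ it equals $k\,\cl H^n\mres\Pi$.
The curvature of its smooth part is unbounded in every neighborhood of every point of $\Pi\times\cl T$.
\end{thm}

If $\cl T$ has positive measure, then for a set of times of positive measure \emph{every} point of the flow is singular.
This remains so if finite unions of smooth flows are counted as regular.
Hence Brakke's almost everywhere regularity theorem is false without a density hypothesis.
The static problem has the opposite answer: stationary integral varifolds were recently shown to be regular almost everywhere \cite{OAI26}.

We stress what is not proved.
Our flows are not closed, and their local topology is unbounded as $t\nearrow1$.
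We do not disprove Ilmanen's conjecture for closed hypersurfaces, and we obtain no pointwise bound on $H$ up to the singular time.
Theorem \ref{main 1} does show that a proof of that conjecture for $n\ge3$ must use information from outside a neighborhood of the singular point.

The mechanism is as follows.
If sheets are allowed to cross, they can merge in finite time, just as Tychonoff's solution of the heat equation \cite{Tyc35} vanishes in finite time.
We build such a collapse in which all crossings are transverse lines that enter the slab on one side and leave on the other.
We then replace each crossing line by a moving row of tiny necks, using the following result.

\begin{thm}\label{main 3}
Let $\Gamma_t\subset\R^2$, $t\in[0,S]$, be a finite union of smooth graphs with a common period that move by curve shortening flow and meet only in transverse double points.
Then $\Gamma_t\times\R$ is a limit, on all of $[0,S]$, of smooth embedded mean curvature flows in $\R^3$ with uniformly bounded mean curvature.
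\end{thm}

A precise statement is Theorem \ref{thm desing}.
The necks are so small that they contribute almost nothing to any given integral of $|H|$.
After they have left the slab, we erase their effect exactly by acting on the flow from outside.

Let us mention the closest earlier work.
Chen and Sun \cite{CS23} constructed embedded flows in $\R^3$ that converge to a plane with multiplicity two as $t\to\infty$.
De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS26} found stationary varifolds, in smooth non-Euclidean metrics, with a double tangent plane and infinite local topology.
Resolving an intersection by Scherk surfaces is a method of Kapouleas \cite{Kap97} and Traizet \cite{Tra96} for minimal surfaces, which Nguyen \cite{Ngu09} applied to translating solitons.
Here the crossing moves and changes its angle, and each row of necks is strongly unstable.
We treat the instability by a topological choice of initial data, in the spirit of Vel\'azquez \cite{Vel94}.
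The exterior control comes from the null controllability theorem of Fursikov and Imanuvilov \cite{FI96}.

Section \ref{sect prelim} contains an identity for the mean curvature vector and a Liouville theorem on Scherk surfaces.
Section \ref{sect desing} proves Theorem \ref{main 3}.
Section \ref{sect collapse} constructs the collapse and proves Theorems \ref{main 1} and \ref{main 2}.
Appendix \ref{appendix} supplies two facts about graphical flows.

\section{Preliminaries}\label{sect prelim}

\subsection{Notation and Evolution Equations}

Taking products with $\R^{n-2}$ reduces everything to $n=2$.
We use coordinates $(x,y,z)$, so that $U=\{|x|<1\}$ and $\Pi=U\cap\{z=0\}$.
The crossing lines will be parallel to $e_y$, and we identify $(x,z)$ with $(x,0,z)$.
We write $S^1_\ell=\R/2\pi\ell\Z$ and $S^1=S^1_1$ for circles in the $y$ variable, and $\T$ for a circle in the $x$ variable.

The graph $z=u(x,y,t)$ moves by mean curvature when
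\begin{equation}\label{graph eqn}
u_t=g^{ij}(Du)u_{ij},\qquad g^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2}.
\end{equation}
For a function $h(x,t)$ this reads $h_t=(\arctan h_x)_x$.

Let $\nu$ be a unit normal and $H\nu$ the mean curvature vector.
Put $L=\Delta+|A|^2$. Along the flow,
\begin{equation}\label{evol eqns}
\partial_tH=LH,\qquad \partial_t\nu=L\nu=-\nabla H.
\end{equation}
The potential $|A|^2$ disappears from the weak form of the equation for $H\nu$.

\begin{lem}\label{lem momentum}
Let $M_t$ be a mean curvature flow of closed surfaces in $\T\times S^1_\ell\times\R$.
Let $e$ be a constant vector, $\nu_e=\langle\nu,e\rangle$, and $\phi$ a smooth function on space-time. Then
$$\left|\frac d{dt}\int_{M_t}H\nu_e\phi-\int_{M_t}H\nu_e\left(\partial_t\phi+\tr_{M_t}D^2\phi\right)\right|\le C|e|\int_{M_t}|H||A||D\phi|.$$
\end{lem}

\begin{proof}
By \eqref{evol eqns},
$$\partial_t(H\nu_e)=\Delta(H\nu_e)-2\Div(H\nabla\nu_e)-\langle\nabla H^2,e\rangle.$$
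Multiply by $\phi$ and integrate by parts.
Since $\Div e^\top=H\nu_e$, the last term produces $\int H^3\nu_e\phi$, which cancels the derivative of the area element.
Since $\Delta\phi=\tr_{M_t}D^2\phi+HD_\nu\phi$, the difference to be estimated equals
$$\int_{M_t}2H^2\nu_eD_\nu\phi+2H\langle\nabla\nu_e,\nabla\phi\rangle+H^2\langle\nabla\phi,e\rangle.$$
This gives the claim.
\end{proof}

\subsection{Scherk Surfaces}

Consider two distinct lines through the origin of the $(x,z)$-plane.
In suitable orthonormal coordinates they are $|x'|/\cos\vartheta=|z'|/\sin\vartheta$.
The associated \emph{Scherk surface} $\Sigma\subset\R\times S^1\times\R$ is
$$\cos^2\vartheta\,\cosh\frac{x'}{\cos\vartheta}-\sin^2\vartheta\,\cosh\frac{z'}{\sin\vartheta}=\cos y.$$
The lines determine it up to the shift $y\mapsto y+\pi$.
It is an embedded minimal surface, invariant under $y\mapsto-y$.
Its four ends converge exponentially to translates of the four rays times $S^1$.
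Its Gauss map is a conformal diffeomorphism onto the sphere minus four points.
The unique point where $\nu=e_y$ lies on the $y$-axis.

We use the following theorem of Meeks and Wolf \cite{MW07}.
\emph{A connected, properly immersed minimal surface in $\R^3$ with infinite symmetry group and area growth constant less than $3\pi$ is a plane, a catenoid, or, up to similarity, the lift of a Scherk surface.}

Through the Gauss map, $L=\frac12|A|^2(\Delta_{S^2}+2)$ on $\Sigma$, and the four punctures have zero capacity.
Hence $L$ has index one, and its bounded null functions are the $\langle w,\nu\rangle$ with $w\in\R^3$ (see \cite{MR91}).
As $|A|$ decays exponentially, the essential spectrum of $L$ is $(-\infty,0]$.
So $L$ has exactly one positive eigenvalue $\lambda$.
Its eigenfunction $\varphi>0$, normalized in $L^2$, decays exponentially, and $L\le0$ on $\varphi^\perp$.
Both $\lambda$ and $\varphi$ depend continuously on the lines.
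Every bounded solution of $\partial_sf=Lf$ satisfies
\begin{equation}\label{unstable ode}
\frac d{ds}\int_\Sigma f\varphi=\lambda\int_\Sigma f\varphi .
\end{equation}

\begin{lem}[Liouville theorem]\label{lem liouville}
Let $f$ be a bounded solution of $\partial_sf=Lf$ on $\Sigma\times(-\infty,0]$ which is even in $y$ and has $\int_\Sigma f(\cdot,0)\varphi=0$.
Then $f=\langle w,\nu\rangle$ for a constant vector $w\perp e_y$.
\end{lem}

\begin{proof}
The part of $\Sigma$ at distance comparable to $R$ from the $y$-axis has area $O(R)$, and $|A|^2\le R^{-2}$ there for large $R$.
Apply the local energy inequalities on this region, over time intervals of length comparable to $R^2$.
They give in turn
$$\iint|\nabla f|^2\le CR,\qquad\iint(\partial_sf)^2\le CR^{-1},\qquad\sup_s\int(\partial_sf)^2\le CR^{-3}.$$
Summing over dyadic $R$ shows that $g=\partial_sf$ is bounded in $L^2(\Sigma)$, uniformly in $s$.
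By \eqref{unstable ode}, $g\perp\varphi$.
Since $g(s)=e^{\tau L}g(s-\tau)$, the spectral theorem gives $\|Lg(s)\|_{L^2}\le C/\tau$ for all $\tau>0$.
Thus $g(s)$ is a bounded null function, so $g(s)=\langle w',\nu\rangle$.
Square integrability forces $w'$ to be parallel to $e_y$, and evenness then forces $w'=0$.
Therefore $f$ is itself a bounded, even null function.
\end{proof}

\section{Embedded Flows Near Crossing Sheets}\label{sect desing}

Throughout this section, $h_1,\dots,h_k:\T\times[0,S]\to\R$ are smooth solutions of \eqref{graph eqn}.
We assume that their graphs meet only in transverse double points, denoted $\xi_1(t),\dots,\xi_I(t)$.
These points divide the union $\Gamma_t$ of the graphs into arcs, which we call \emph{edges}.
Let $N_r(t)$ be the $r$-neighborhood of the crossing circles $\{\xi_i(t)\}\times S^1_\ell$.
The following is the precise form of Theorem \ref{main 3}.

\begin{thm}\label{thm desing}
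There are constants $\Lambda$ and $C$ such that, for all small $\ell>0$, there is a smooth mean curvature flow $(M^\ell_t)_{t\in[0,S]}$ of closed embedded surfaces in $\T\times S^1_\ell\times\R$ with the following properties.
\begin{enumerate}
\item $|H|\le\Lambda$.
\item Fix a small $r>0$. As $\ell\to0$, $M^\ell_t\setminus N_r(t)$ converges smoothly and with multiplicity one to the cylinder over $\Gamma_t$, uniformly in $t$. For small $\ell$, the area of $M^\ell_t\cap N_r(t)$ is at most $Cr\ell$.
\item $M^\ell_0=\Gamma_0\times S^1_\ell$ outside $N_{C\sqrt\ell}(0)$.
\item For each $i$ and $t$, $M^\ell_t$ has a point at distance $o(1)$ from $\xi_i(t)$ where $|A|\ge1/(C\ell)$.
\end{enumerate}
\end{thm}

The proof is a continuity argument in three steps.
A bound on $H$ determines the shape of the surface.
The shape improves the bound on $H$, as long as one unstable coordinate per crossing stays bounded.
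Finally, we choose the initial surface so that these coordinates do stay bounded.

A graph that meets no other graph can be set aside, so we assume there are none.
In this section, the constants $C$ and $c$ may depend on the $h_a$, but not on $\ell$ or $\Lambda$.
Constants that also depend on $\Lambda$ are written $C_\Lambda$.

\subsection{Initial Data}

Let $\Sigma_{i,t}$ be a Scherk surface for the two tangent lines of $\Gamma_t$ at $\xi_i(t)$, chosen continuously in $t$.
This is a compact family.
Fix $R_0$ so large that each $\Sigma_{i,t}\cap\{|x|\ge R_0/2\}$ consists of four graphs $z=u(x,y)$, and the two on each side are at vertical distance at least $c|x|$.
Fix $K_0$ such that $|Du|+|D^2u|\le K_0-1$ on these ends and $|\partial_xh_a|\le K_0-1$.
Fix $R_1$ with $\Sigma_{i,t}\cap\{|x|\le2R_0\}\subset\{|z|<R_1-1\}$, and put $Q_R=\{|x|\le R,\ |z|\le R_1\}$.
Finally, fix a small $\epsilon_0>0$.

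\begin{definition}
An oriented, closed, embedded surface $M\subset\T\times S^1_\ell\times\R$, invariant under $y\mapsto-y$, is \emph{$t$-admissible} if there are points $\zeta_i$ of the $(x,z)$-plane with $|\zeta_i-\xi_i(t)|\le\epsilon_0$ such that the following hold.
\begin{enumerate}
\item[(a)] In $Q_{2R_0}$, the surface $\ell^{-1}(M-\zeta_i)$ is a normal graph over $\Sigma_{i,t}$ with $C^2$ norm at most $\epsilon_0$. Its point with $\nu=e_y$ lies on the $y$-axis.
\item[(b)] Outside the \emph{boxes} $\zeta_i+\ell Q_{R_0}$, the surface has one component for each edge of $\Gamma_t$. This component, called a \emph{wing}, joins the Scherk ends that correspond to the two ends of the edge. It is a graph $z=u(x,y)$ with $|Du|+\ell|D^2u|\le K_0$.
\end{enumerate}
\end{definition}

The Gauss map of $\Sigma_{i,t}$ is a diffeomorphism onto its image and $\epsilon_0$ is small.
So an admissible surface has exactly one point with $\nu=e_y$ in each box, and none elsewhere.
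The $\zeta_i$ are therefore determined by $M$ and depend smoothly on it.
On a wing, let $\rho$ be the distance in the $x$ direction to the nearer of the two points $\zeta_i$ at its ends.
In the boxes put $\rho=0$.

We first build one $0$-admissible surface.
In the box around $\xi_i(0)$ take $\xi_i(0)+\ell\Sigma_{i,0}$.
On an adjacent edge in the graph of $h_a(\cdot,0)$, let $\bar h$ be the affine function tangent to $h_a(\cdot,0)$ at the crossing, and let $z=u_\Sigma$ be the corresponding end of $\xi_i(0)+\ell\Sigma_{i,0}$.
Take a cutoff $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
$$u=\bar h+\left(1-\chi\left(\frac\rho{R_0\ell}\right)\right)(h_a-\bar h)+\chi\left(\frac\rho{\sqrt\ell}\right)(u_\Sigma-\bar h).$$
This equals $h_a$ for $\rho\ge2\sqrt\ell$.
We have $h_a-\bar h=O(\rho^2)$, while $u_\Sigma-\bar h$ is $O(\ell)$ with exponentially decaying derivatives.
Hence $|D(u-u_\Sigma)|\le C\rho$ and $|D^2(u-u_\Sigma)|\le C$.
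Since $\rho|D^2u_\Sigma|\le C$, the resulting embedded surface has $|H|\le C$.

Next we define the unstable coordinates.
Extend the eigenfunction $\varphi$ of $\Sigma_{i,t}$ to a function $\Phi_{i,t}$ on $\R\times S^1\times\R$, jointly continuous in position and $t$, with $|\Phi_{i,t}|\le Ce^{-c(|x|+|z|)}$.
For a $t$-admissible surface put
$$\alpha_i=\ell^{-2}\int H(X)\,\Phi_{i,t}\left(\frac{X-\zeta_i}\ell\right)d\cl H^2(X),$$
where the integral is over the lift of the surface to $\R\times S^1_\ell\times\R$.
Fix $B\ge1$, independent of $\ell$, such that $|\alpha_i|\le B/4$ for the surface just built.

Let $\psi_i\ge0$ be a smooth function on $\Sigma_{i,0}$, even in $y$ and supported in the interior of $Q_{R_0}$, with $\int\varphi L\psi_i=\lambda\int\varphi\psi_i=1$.
For $\beta\in[-2B,2B]^I$, displace our surface in the $i$th box by $\ell^2\beta_i\psi_i\nu$.
Call the result $M_0^\beta$, and let $M^\beta_t$ be its mean curvature flow.
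The displacement changes $H$ by $\beta_iL\psi_i+O(\ell)$.
So for small $\ell$ these surfaces are $0$-admissible with strict inequalities, and they satisfy
\begin{equation}\label{initial bounds}
|\alpha_i(0)-\beta_i|\le B/2,\qquad \ell^{j+1}|\nabla^jA|+\ell^j|\nabla^jH|\le C_j\quad(j\ge0).
\end{equation}

\subsection{The Shape of Flows with $H$ Bounds}

Let $\Lambda\ge1$.
We call $M_t=M^\beta_t$ \emph{$\Lambda$-controlled on $[0,t_*]$} if, at each time $t$ of this interval, it is smooth and $t$-admissible with $|H|\le\Lambda$.
Limits as $\ell\to0$ are always taken with $\Lambda$ fixed.

\begin{lem}\label{lem shape}
A $\Lambda$-controlled flow satisfies
\begin{equation}\label{curv decay}
|A|\le C\left(\ell^{-1}e^{-c\rho/\ell}+\Lambda\right),\qquad|\zeta_i'(t)|\le C\Lambda.
\end{equation}
Moreover, the following hold as $\ell\to0$, uniformly over all $\Lambda$-controlled flows and all $t\le t_*$.
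\begin{enumerate}
\item $\zeta_i(t)-\xi_i(t)\to0$. Each wing converges uniformly to the cylinder over its edge, and smoothly away from the crossings.
\item $\ell^{-1}(M_t-\zeta_i(t))$ converges to $\Sigma_{i,t}$ smoothly on compact sets.
\end{enumerate}
In particular, for small $\ell$ the inequalities defining admissibility are strict.
\end{lem}

\begin{proof}
Admissibility gives $\ell|A|\le C$.
By \eqref{initial bounds}, the derivative estimates of \cite{EH91}, and linear estimates for $\partial_tH=LH$,
\begin{equation}\label{deriv bounds}
\ell^{j+1}|\nabla^jA|\le C_j,\qquad\ell^j|\nabla^jH|\le C_j\Lambda.
\end{equation}
At the point where $\nu=e_y$ we have $|A^{-1}|\le C\ell$.
Differentiating the equation $\nu=e_y$ in time shows that this point has speed at most $|H|+C\ell|\nabla H|\le C\Lambda$.

To estimate $A$, dilate a wing by $\ell^{-1}$.
In these units, $H$ and its derivatives are $O(\Lambda\ell)$.
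The function $q=u_y$ solves a uniformly elliptic equation $\partial_i(b^{ij}\partial_jq)=\pm\partial_yH$ whose coefficients have bounded derivatives.
It has mean zero on each circle $\{x=\text{const}\}$, so $\int q^2dy\le\int q_y^2\,dy$.
Test the equation with $q\chi^2e^{-2c|x-x_0|}$, where $\chi(x)$ cuts off within unit distance of the two ends.
For small $c$, the derivative of the exponential is absorbed, and
$$\int|Dq|^2\chi^2e^{-2c|x-x_0|}\le C\left(e^{-2cd}+\Lambda^2\ell^2\right).$$
Here $d$ is the distance from $x_0$ to the ends.
Interior estimates give $|q|+|Dq|\le C(e^{-cd}+\Lambda\ell)$ at $x_0$.
The mean curvature equation gives the same bound for $u_{xx}$.
This proves \eqref{curv decay}.
In the original units, we also obtain
\begin{equation}\label{slope osc}
|u_y|\le C(e^{-c\rho/\ell}+\Lambda\ell),\qquad|Du(p)-Du(p')|\le C\left(e^{-c\rho(p)/\ell}+\Lambda\rho(p')\right)
\end{equation}
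for points $p,p'$ in the same half of a wing with $\rho(p)\le\rho(p')$.

It suffices to prove (1) and (2) along a subsequence of any sequence of flows and times with $\ell\to0$.
Dilate the $i$th box and its four wings about $\zeta_i$ by $\ell^{-1}$.
By \eqref{deriv bounds}, a subsequence converges smoothly to a connected minimal surface $\Sigma'$, periodic and even in $y$.
By \eqref{curv decay}, its four ends are asymptotic to half-planes, so its area growth constant is $2\pi$.
By the theorem of Meeks and Wolf, it is a Scherk surface up to similarity.
It has exactly one point with $\nu=e_y$ in each period $2\pi$, and this point is on the $y$-axis.
So $\Sigma'$ is the Scherk surface of some pair of lines.
In particular, opposite ends of $\Sigma'$ have equal slopes.

Now consider the wings along the graph of one $h_a$.
They are uniformly Lipschitz in $(x,y,t)$, and at a box their height differs from that of $\zeta_i$ by $O(\ell)$.
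A subsequence therefore converges uniformly to a Lipschitz function $\tilde h(x,t)$ with $\tilde h(\cdot,0)=h_a(\cdot,0)$, while the $\zeta_i$ converge to Lipschitz curves.
Away from these curves, the convergence is smooth up to $t=0$ by interior estimates.
There $\tilde h$ solves \eqref{graph eqn}, and $|\tilde h_{xx}|\le C\Lambda$.
By \eqref{slope osc}, the one-sided values of $\tilde h_x$ on such a curve are the slopes of opposite ends of a surface $\Sigma'$, so they agree.
Thus $\tilde h$ is $C^{1,1}$ in $x$ and solves \eqref{graph eqn} almost everywhere. Consequently
$$\frac d{dt}\int_\T(\tilde h-h_a)^2=-2\int_\T\left(\arctan\tilde h_x-\arctan\partial_xh_a\right)\left(\tilde h_x-\partial_xh_a\right)\le0,$$
and $\tilde h=h_a$.
The limit of $\zeta_i(t)$ lies on two of the graphs and within $\epsilon_0$ of $\xi_i(t)$, so it is $\xi_i(t)$.
This proves (1).
It also shows that $\Sigma'$ has the same lines as $\Sigma_{i,t}$.
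Condition (a) excludes the shift by $\pi$, which proves (2).
The strictness of (b) follows from (1), (2), \eqref{curv decay} and \eqref{slope osc}.
\end{proof}

Take a sequence of $\Lambda$-controlled flows with $\ell\to0$, and times $t_\ell\le t_*$.
Regard the original, unscaled mean curvature $H$ as a function on $\ell^{-1}(M_{t_\ell+\ell^2s}-\zeta_i(t_\ell))$.
By Lemma \ref{lem shape} and \eqref{deriv bounds}, a subsequence converges smoothly on compact sets to a solution of
$$\partial_sf=Lf,\qquad|f|\le\Lambda,$$
on a static surface $\Sigma=\Sigma_{i,t}$. We call $f$ a \emph{neck limit}.
It is even in $y$.
Either it is defined for all $s\le0$, or it starts at a finite time with $|f|\le C$, by \eqref{initial bounds}.
Dominated convergence gives
\begin{equation}\label{alpha limit}
\alpha_i(t_\ell+\ell^2s)\to\int_\Sigma f(\cdot,s)\varphi .
\end{equation}

\subsection{Improving the $H$ Bound}

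By Lemma \ref{lem liouville}, the main task is to bound the translation part of a neck limit.
We do so with Lemma \ref{lem momentum}.
This requires a quantitative form of the statement that opposite wings have equal slopes.

Fix $r_0>0$ so small that the disk of radius $4r_0$ about any $\xi_i(t)$ meets $\Gamma_t$ in just two nearly straight arcs.

\begin{lem}\label{lem slopes}
Consider a $\Lambda$-controlled flow with $\ell$ small, and fix $i$ and $t_0\le t_*$.
For each of the two graphs through $\xi_i(t_0)$ there is a number $\sigma$, differing by $o(1)$ from its slope there, such that
\begin{equation}\label{slope est}
|Du-(\sigma,0)|\le Ce^{-c\rho/\ell}+C_\Lambda\left(\rho+\sqrt{t_0-t}+\sqrt\ell\right)
\end{equation}
on both wings along this graph.
This holds within distance $2r_0$ of $\xi_i(t_0)$, provided $t_0-t\ge0$ is small depending on $\Lambda$.
\end{lem}

\begin{proof}
At time $t_0$, cut the four wings at $\rho=\sqrt\ell$.
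By \eqref{slope osc} and \eqref{curv decay}, the outer conormal along the $j$th cut is within $C\Lambda\ell$ of a constant unit vector $n_j$ of the $(x,z)$-plane.
The piece that is cut out has area $O(\ell^{3/2})$, and each cut has length $2\pi\ell(1+O(\Lambda\ell))$.
The divergence theorem gives
$$(n_1+n_3)+(n_2+n_4)=O(\Lambda\sqrt\ell),$$
where opposite wings are grouped together.
Now $n_1+n_3\perp n_1-n_3$ and $n_2+n_4\perp n_2-n_4$, and the two differences are close to transverse directions.
So each of the two sums is $O(\Lambda\sqrt\ell)$.
With \eqref{slope osc}, this proves \eqref{slope est} at $t=t_0$.

For $t<t_0$ put $d=\sqrt{t_0-t}+\sqrt\ell$.
During $[t,t_0]$ the point $\zeta_i$ moves by less than $d/2$.
On each wing, take the difference quotient of $u$ between the two values of $x$ at distances $d$ and $2d$ from $\zeta_i(t_0)$.
Since $|u_t|\le C\Lambda$, it changes by at most $C\Lambda d$ during $[t,t_0]$.
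Applying \eqref{slope osc} at both times completes the proof.
\end{proof}

\begin{lem}\label{lem translation bound}
Let $f$ be a neck limit on $\Sigma$.
Let $\sigma,\sigma'$ be the slopes of the two lines of $\Sigma$, in either order, and put $e=(1,0,\sigma')$.
Then for all $R\ge1$
\begin{equation}\label{translation bound}
\left|\frac1R\int_\Sigma f(\cdot,0)\,\nu_e\,\exp\left(-\frac{(1+\sigma^2)x^2}{4R^2}\right)\right|\le C+\frac{C\Lambda}R.
\end{equation}
\end{lem}

\begin{proof}
We work on a flow of the defining sequence, with $t_0=t_\ell$.
Until we pass to the limit, $\sigma$ and $\sigma'$ denote the numbers from Lemma \ref{lem slopes}, and $e=(1,0,\sigma')$.
Let $x_0$ be the $x$ coordinate of $\zeta_i(t_0)$. Put
$$\kappa=\frac1{1+\sigma^2},\qquad\tau=t_0-t+R^2\ell^2,\qquad G=\tau^{-1/2}\exp\left(-\frac{(x-x_0)^2}{4\kappa\tau}\right).$$
Let $\chi(x,z)$ be a cutoff which equals $1$ within distance $r_0$ of $\xi_i(t_0)$ and vanishes beyond distance $2r_0$.
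For a small $\tau_0>0$ and $t\in[\max(0,t_0-\tau_0),t_0]$, consider
$$J(t)=\ell^{-1}\int_{M_t}H\nu_e\chi G.$$

Apply Lemma \ref{lem momentum} with $\phi=\chi G$.
Terms with a derivative of $\chi$ are supported where $|x-x_0|\ge c$, so they contribute at most $C_\Lambda$.
Also
$$\partial_tG+\tr_{M_t}D^2G=\left(|\nabla x|^2-\kappa\right)G_{xx}.$$
On the wings of slope $\sigma$, the factor $|\nabla x|^2-\kappa$ is bounded by a multiple of the right side of \eqref{slope est}.
On the wings of slope $\sigma'$, the same is true of $\nu_e$.
In the box, both factors are bounded.
Using \eqref{curv decay}, we get
\begin{align*}
|J'|\le C_\Lambda&+\ell^{-1}\int_{M_t}\chi\left(C\Lambda e^{-c\rho/\ell}+C_\Lambda\left(\rho+\sqrt\tau+\sqrt\ell\right)\right)|G_{xx}|\\
&+\ell^{-1}\int_{M_t}\chi\left(C\Lambda\ell^{-1}e^{-c\rho/\ell}+C_\Lambda\right)|G_x|.
\end{align*}
Here $\big||x-x_0|-\rho\big|\le C(\ell+\Lambda\tau)$, and
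$$|G_{xx}|\le C\tau^{-3/2}e^{-c(x-x_0)^2/\tau},\qquad|G_x|\le C|x-x_0|\,\tau^{-3/2}e^{-c(x-x_0)^2/\tau}.$$
The measure $\ell^{-1}\cl H^2$ gives mass $O(\ell)$ to the box, and on each wing it projects to at most $C\,dx$.
Therefore
$$|J'|\le C\Lambda\ell\,\tau^{-3/2}+C_\Lambda\left(\tau^{-1/2}+\sqrt\ell\,\tau^{-1}\right).$$
The integral of this over our time interval is at most $C\Lambda/R+C_\Lambda\sqrt{\tau_0}+o(1)$.

At the left endpoint of the interval, $|J|\le C+o(1)$.
If the endpoint is $0$, this follows from \eqref{initial bounds}.
Otherwise $G\le\tau_0^{-1/2}$ there, and Lemma \ref{lem shape}(1) gives $|H|\le C$ outside a set of area $o(\ell)$.
Finally, $J(t_0)$ converges to the expression in \eqref{translation bound}.
Let $\ell\to0$, and then let $\tau_0\to0$.
\end{proof}

\begin{prop}\label{prop improve}
For every sufficiently large $\Lambda$, the following holds for all small $\ell$.
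If a flow is $\Lambda$-controlled on $[0,t_*]$ and $|\alpha_i|\le3B$ there for all $i$, then $|H|\le\Lambda/2$ on $[0,t_*]$.
\end{prop}

\begin{proof}
Fix $\epsilon>0$.
We claim that, for large $\Lambda$, every neck limit of such flows has $|f(\cdot,0)|<\epsilon\Lambda$ in $Q_{2R_0}$.
Otherwise there are $\Lambda_j\to\infty$ and neck limits $f_j$ which violate this.
Suppose $f_j$ starts at time $-s_j\in[-\infty,0]$.
The maximum principle gives $\epsilon\Lambda_j\le Ce^{Cs_j}$, so $s_j\to\infty$.
A subsequence of $f_j/\Lambda_j$ thus converges to a nonzero, bounded, even, ancient solution $\hat f$ on a Scherk surface $\Sigma$.
By \eqref{alpha limit}, $\int\hat f(\cdot,0)\varphi=0$.
So $\hat f=\langle w,\nu\rangle$ with $w\perp e_y$, by Lemma \ref{lem liouville}.

Divide \eqref{translation bound} by $\Lambda_j$ and let $j\to\infty$.
Then $\hat f$ satisfies that inequality with right side $C/R$.
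Now let $R\to\infty$.
The function $\nu_e$ tends to zero along the ends of slope $\sigma'$.
We obtain $\langle w,N\rangle\langle e,N\rangle=0$, where $N$ is the unit normal of the line of slope $\sigma$.
Since $\langle e,N\rangle\ne0$, the vector $w$ is parallel to this line.
By symmetry it is parallel to the other line too.
Hence $w=0$, a contradiction.

By the claim, $|H|\le\epsilon\Lambda$ in the boxes for all $t\le t_*$, once $\ell$ is small.
On a wing, $u_t$ solves the linearization of \eqref{graph eqn}, which has no term of order zero, and $|H|\le|u_t|\le C|H|$.
The maximum principle gives $|H|\le C(1+\epsilon\Lambda)$ everywhere.
Choose $\epsilon$ small and then $\Lambda$ large.
\end{proof}

\subsection{Choosing the Initial Surface}

\begin{proof}[Proof of Theorem \ref{thm desing}]
Fix a large $\Lambda$ as in Proposition \ref{prop improve}, and let $\ell$ be small.
Let $t_*(\beta)$ be the supremum of the times $t\le S$ such that $M^\beta$ is $\Lambda$-controlled and $\max_i|\alpha_i|<3B$ on $[0,t]$.
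It is positive by \eqref{initial bounds}.
Since $\ell|A|\le C$, the flow remains smooth and embedded up to and beyond $t_*$.
By Lemma \ref{lem shape} and Proposition \ref{prop improve}, it is $\Lambda$-controlled on $[0,t_*]$ with strict inequalities.
So either $t_*=S$, or $|\alpha_i(t_*)|=3B$ for some $i$.

Define
$$W_i^\pm=\{\beta\in[-2B,2B]^I:\ \pm\alpha_i(t)>B\text{ for some }t\le t_*(\beta)\}.$$
The time in this definition can be taken less than $t_*(\beta)$.
So these sets are relatively open, by continuous dependence on the initial surface.
By \eqref{initial bounds}, $W_i^\pm$ contains the face $\{\beta_i=\pm2B\}$.

We check that $W_i^+\cap W_i^-=\emptyset$.
Fix $s_1$ such that $e^{\lambda s_1}\ge4$ for all the surfaces $\Sigma_{i,t}$.
Suppose that $|\alpha_i(t_0)|\ge B$.
By \eqref{unstable ode} and \eqref{alpha limit},
$$\alpha_i(t_0+\ell^2s)=e^{\lambda s}\alpha_i(t_0)+o(1)\qquad\text{for }0\le s\le\min\{s_1,\ell^{-2}(t_*-t_0)\},$$
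uniformly in $\beta$ and $t_0$.
Since $|\alpha_i|\le3B$, this forces $t_*-t_0<\ell^2s_1$.
Thus $\alpha_i$ keeps its sign on $[t_0,t_*]$, as required.

The continuous functions $\dist(\beta,(W_i^+)^c)-\dist(\beta,(W_i^-)^c)$ have opposite signs on the faces $\{\beta_i=\pm2B\}$.
By the Poincar\'e--Miranda theorem, they have a common zero $\beta$.
By disjointness, this $\beta$ lies in none of the $W_i^\pm$.
Then $|\alpha_i|\le B$ on $[0,t_*]$ for all $i$, and so $t_*=S$.
Properties (1)--(4) follow from the construction of $M_0^\beta$, admissibility, and Lemma \ref{lem shape}.
\end{proof}

\section{Collapsing Sheets in Finite Time}\label{sect collapse}

Fix $k\ge2$.
The collapse is a sequence of stages, each indexed by a large even integer $m$.
A stage lasts for a time of about $m^{-1/2}$, and it multiplies the height of the sheets by roughly $m^{-m/4}$.
In this section $\|\cdot\|$ is the spatial $C^{8,1/2}$ norm, and constants do not depend on $m$.

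\subsection{Crossing Sheets that Decay Quickly}

Given $\theta\in(0,1/4)$, put
$$t_0=\frac\theta m,\qquad t_1=\frac1{4m},\qquad t_2=\frac1{2m},\qquad t_3=m^{-1/2}.$$

\begin{lem}\label{lem pulse}
There is $C_1=C_1(k)\ge1$ with the following property.
Let $m$ be even and large depending on $k$ and $\theta$, and let $0<\delta\le m^{-8m}$.
Then there are a circle $\T\supset[-m,m]$ and solutions $h_1,\dots,h_k$ of \eqref{graph eqn} on $\T\times[t_0,t_3]$, with $\|h_a(\cdot,t)\|\le\delta m^{2m}$, such that:
\begin{enumerate}
\item Any two of the graphs cross, and the graphs meet only in transverse double points, all in $|x|<m$. These points lie in $\{x<-5\}$ for $t\le t_2$, and in $\{x>5\}$ for $t=t_3$.
\item On $|x|\le5$ we have $h_1<\dots<h_k$ for $t\le t_2$, and
\begin{align*}
|h_a|&\le\left(C_1\theta^{-1}e^{-6/\theta}\right)^m\delta m^m&&\text{at }t=t_0,\\
h_{a+1}-h_a&\ge e^{-C_1m}\delta m^m&&\text{for }t\in[t_1,t_2],\\
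h_{a+1}-h_a&\ge e^{-C_1m}\delta m^{3m/4},\quad|h_a|\le e^{C_1m}\delta m^{3m/4}&&\text{at }t=t_3.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
We begin with the heat equation. Put
$$\bar x=x+10,\qquad V=7m^{3/4},\qquad G=t^{-1/2}e^{-\bar x^2/4t},\qquad\eta=\frac{\bar x-Vt}{\sqrt{2t}}.$$
Let $\He_j$ be the monic Hermite polynomials, so that $\He_{j+1}=\eta\He_j-\He_j'$ and $\He_j'=j\He_{j-1}$. Then
$$p_j=(-2\partial_x-V)^jG=(2/t)^{j/2}\He_j(\eta)\,G$$
solves the heat equation.
Put $P_a=ap_m+a^2p_{m-1}$ for $0\le a\le k$.
Differentiating $G=\pi^{-1/2}\int e^{i\bar x\omega-t\omega^2}d\omega$ gives $\|P_a(\cdot,t_0)\|\le(C_{k,\theta}m)^{m+10}$.

For $0\le b<a\le k$ and $t\le t_3$,
\begin{equation}\label{differences}
P_a-P_b=(a-b)(2/t)^{m/2}G\,q(\eta),\qquad q=\He_m+(a+b)\sqrt{t/2}\,\He_{m-1}.
\end{equation}
The polynomial $q$ is the characteristic polynomial of a symmetric tridiagonal matrix.
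Its off-diagonal entries are $\sqrt1,\dots,\sqrt{m-1}$, and its diagonal is $0,\dots,0,-(a+b)\sqrt{t/2}$.
So $q$ has $m$ simple real zeros, all in $|\eta|\le3\sqrt m$. Hence
\begin{equation}\label{outer bounds}
G\left(\tfrac14|\bar x/t-V|\right)^m\le P_a-P_b\le kG\left(2|\bar x/t-V|\right)^m\qquad\text{when }|\eta|\ge4\sqrt m.
\end{equation}
By the choice of $V$,
\begin{equation}\label{position}
\eta\ge4\sqrt m\ \text{ if }x\ge-5,\ t\le t_2;\qquad\eta\le-4\sqrt m\ \text{ if }x\le5,\ t=t_3.
\end{equation}
On $|x|\le5$, the quantity $|\bar x/t-V|$ is at most $15m/\theta$ at $t_0$, comparable to $m$ on $[t_1,t_2]$, and comparable to $m^{3/4}$ at $t_3$.
There $G\le(m/\theta)^{1/2}e^{-25m/4\theta}$ at $t_0$, and $G=e^{O(m)}$ on $[t_1,t_3]$.
So the functions $\delta P_a$ satisfy (2).

We also need lower bounds in the region $|\eta|\le4\sqrt m$.
There $|\bar x|\le13\sqrt{mt}$, so $|x|<m$ and $G\ge e^{-Cm}$.
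The Christoffel--Darboux formula gives
$$m\He_{m-1}^2-\eta\He_{m-1}\He_m+\He_m^2=(m-1)!\sum_{j<m}\frac{\He_j^2}{j!}\ge(m-1)!.$$
Thus $\max(|\He_m|,|\He_{m-1}|)\ge1$ in this region, and
\begin{equation}\label{inner bound}
\max(|p_m|,|p_{m-1}|)\ge e^{-Cm}\qquad\text{when }|\eta|\le4\sqrt m.
\end{equation}
Consider the $m+1$ points consisting of $\eta=\pm4\sqrt m$ and the zeros of $\He_{m-1}$.
The zeros of $\He_m$ and $\He_{m-1}$ interlace.
So at these points $P_a-P_b$ alternates in sign and has absolute value at least $e^{-Cm}$.

We now pass to the nonlinear equation.
At time $t_0$ take $h_a=\delta(\chi P_a+(1-\chi)a\epsilon)$, where $\chi$ is a compactly supported cutoff equal to $1$ on a very long interval, and $\epsilon>0$ is very small.
Regard these as functions on a long circle $\T$.
By \eqref{outer bounds}, each $h_a-h_b$ has exactly $m$ zeros, all simple.
Lemma \ref{lem small data} gives solutions for unit time with $\|h_a\|\le\delta m^{2m}$.
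If the interval is long enough and $\epsilon$ is small enough, it also gives
\begin{equation}\label{nonlinear error}
|h_a-\delta P_a|\le\delta m^{-m}\qquad\text{on }[-m,m]\times[t_0,t_3].
\end{equation}
So $h_a-h_b$ has at least $m$ sign changes in $|\eta|<4\sqrt m$, up to and slightly beyond $t_3$.
It solves a linear parabolic equation on $\T$.
By \cite{Ang88}, its number of zeros is nonincreasing and drops at every multiple zero.
Therefore it has exactly $m$ zeros at each time, and they are simple and lie in $|\eta|<4\sqrt m$.

At a triple point, \eqref{differences} and \eqref{nonlinear error} would give $|p_m+jp_{m-1}|\le2m^{-m}$ for two different integers $j\in[1,2k]$.
This contradicts \eqref{inner bound}.
Now (1) follows from \eqref{position}.
The ordering in (2) follows from (1) and the signs at $\eta=4\sqrt m$.
The other bounds in (2) follow from \eqref{nonlinear error} and the fact that $h_a=\delta P_a$ on $[-m,m]$ at time $t_0$.
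\end{proof}

\subsection{One Stage of the Collapse}

From now on, all surfaces are $2\pi$-periodic in $y$, and integrals are taken over one period in $U$.
Fix a continuous increasing function $\Psi$ with $\Psi(0)=0$. Put
$$d(M)=\sup\left\{\left|\int_M\phi-k\int_\Pi\phi\right|:\ |\phi|\le1,\ |D\phi|\le1\right\}.$$

\begin{definition}
Smooth functions $u_1,\dots,u_k$ on $[-5,5]\times S^1$ form an \emph{$(m,\gamma)$-stack} if $0<\gamma\le m^{-8m}$ and
$$u_{a+1}-u_a\ge e^{-2C_1m}\gamma,\qquad|u_a|\le e^{2C_1m}\gamma,\qquad\|u_a\|\le m^{3m}\gamma.$$
\end{definition}

Put $m_j=2j^4$.

\begin{prop}\label{prop stage}
Let $j$ be large and $m=m_j$.
Given an $(m,\gamma)$-stack, there is a smooth, properly embedded flow $(M_t)_{t\in[t_0,t_3]}$ in $U$ which starts at the graphs of this stack and ends at the graphs of an $(m_{j+1},\gamma')$-stack.
At all times,
\begin{equation}\label{stage bounds}
d(M_t)\le m^{-m},\qquad\int_{M_t}\Psi(|H|)\le(4\pi k+1)\Psi(m^{-m})+m^{-m}.
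\end{equation}
Every point of $\Pi$ is, at some time, within distance $1/m$ of a point of $M_t$ where $|A|\ge m$.
The constant $\theta$ in $t_0$ depends only on $k$.
\end{prop}

\begin{proof}
Let $C_2$ be the constant of Lemma \ref{lem control}, and put $D=4C_2+3C_1+2$.
Fix $\theta$ so small that $C_1\theta^{-1}e^{-6/\theta}\le e^{-(D+2C_1+1)}$.
Take the functions $h_a$ of Lemma \ref{lem pulse} with
$$\delta=e^{Dm}m^{-m}\gamma.$$
Put $g=e^{-2C_1m}\gamma$.
Then $|h_a|\le e^{-m}g$ on $|x|\le5$ at time $t_0$.

\emph{Step 1: the interval $[t_0,t_1]$.}
We let the $h_a$ flow in from outside until they dominate the given stack.
Take a fixed cutoff $\chi(x)$ supported in $|x|<5$ and equal to $1$ on $|x|\le4$.
Let $\tilde u_a$ solve \eqref{graph eqn} on $\T\times S^1$ with
$$\tilde u_a=\chi u_a+(1-\chi)(h_a+ag)\qquad\text{at }t=t_0.$$
Put $v_a=\tilde u_a-h_a$.
At time $t_0$ we have $v_{a+1}-v_a\ge g/2$, $|v_a|\le2e^{2C_1m}\gamma$, and $\|\tilde u_a\|\le Cm^{3m}\gamma$.
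The heat equation preserves the first inequality.
By Lemma \ref{lem small data}, $\tilde u_a$ and $h_a$ differ from the corresponding heat flows by at most $C(m^{3m}\gamma)^3\le Cm^{-7m}\gamma$, which is much less than $g$.
So $v_{a+1}>v_a$ throughout, and the $\tilde u_a$ remain strictly ordered on $|x|\le5$.
The same lemma gives
$$\|v_a(\cdot,t_1)\|_{C^5}\le e^{(2C_1+1)m}\gamma.$$

\emph{Step 2: the interval $[t_1,t_2]$.}
We remove the $v_a$ exactly.
Apply Lemma \ref{lem control} to each sheet, with $\bar u=h_a$ and $\tau=1/(4m)$.
This continues $\tilde u_a$ as a solution on $|x|<2$, with $\tilde u_a=h_a$ at time $t_2$ and
$$\|\tilde u_a-h_a\|_{C^2}\le e^{(4C_2+2C_1+1)m}\gamma.$$
On this interval $h_{a+1}-h_a\ge e^{(D-C_1)m}\gamma$, which is larger by the factor $e^m$.
So the sheets remain disjoint.
In Steps 1 and 2, all graphs have $C^2$ norm at most $m^{-4m}$, which gives \eqref{stage bounds}.

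\emph{Step 3: the interval $[t_2,t_3]$.}
Apply Theorem \ref{thm desing} to the $h_a$ on this interval, with $1/\ell$ a large integer.
The lifted flow $M^\ell_t$ is then $2\pi$-periodic in $y$.
At time $t_2$ the crossings lie in $x<-5$, so $M^\ell_{t_2}$ agrees on $|x|<2$ with the surface at the end of Step 2.
The three flows join smoothly in $U$, because \eqref{graph eqn} determines all time derivatives from the time-slice.

The bound on $d$ holds for small $\ell$ by Theorem \ref{thm desing}(2).
For the integral bound, first choose $r$ so small that $N_r(t)$ contributes at most $Cr\Psi(\Lambda)\le m^{-m}$, where $C$ and $\Lambda$ come from that theorem.
These constants depend on the stage, but not on $r$ or $\ell$.
Then choose $\ell$ so small that $|H|\le m^{-m}$ outside $N_r(t)$.
Each crossing travels continuously from $x<-5$ to $x>5$, so Theorem \ref{thm desing}(4) gives the statement about $|A|$.

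At time $t_3$, the part of $M^\ell_{t_3}$ over $|x|\le5$ consists of $k$ graphs which converge smoothly to the $h_a$ as $\ell\to0$. Put
$$\gamma'=\delta m^{3m/4}=e^{Dm}m^{-m/4}\gamma\le m^{-(8+1/5)m}.$$
Since $m_{j+1}/m_j\to1$, we have $\gamma'\le m_{j+1}^{-8m_{j+1}}$ for large $j$.
By Lemma \ref{lem pulse}, the final graphs form an $(m_{j+1},\gamma')$-stack when $\ell$ is small.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{prop}\label{prop collapse}
Let $T\in(0,1]$ and $\epsilon>0$.
There is a smooth, properly embedded flow $(M_t)_{t\in(0,T)}$ in $U\subset\R^3$, $2\pi$-periodic in $y$, such that:
\begin{enumerate}
\item $d(M_t)\le\epsilon$ and $\int_{M_t}\Psi(|H|)\le\epsilon$ for all $t$;
\item $d(M_t)\to0$ as $t\searrow0$, and $d(M_t)=O((T-t)^N)$ as $t\nearrow T$ for every $N$;
\item $|A|$ is unbounded in every neighborhood of every point of $\Pi\times\{T\}$.
\end{enumerate}
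\end{prop}

\begin{proof}
The length of stage $j$ is comparable to $j^{-2}$ and does not depend on the stack.
So for large $j_0$, the stages $j\ge j_0$ have total length $T-T'$ with $T'\in[T/2,T]$.

Fix a smooth function $\psi\ge0$ on $\R/20\Z$ which vanishes on $[-1,1]$ but not identically.
For small $\gamma$, solve \eqref{graph eqn} on $[0,T']$ with initial data $a\gamma\psi$, for $a=1,\dots,k$.
By the strong maximum principle, these solutions are strictly ordered for $t>0$.
By Lemma \ref{lem small data}, they have norm at most $C\gamma$, and at time $T'$ consecutive ones differ by at least $c_T\gamma$.
Here $c_T>0$ is independent of $j_0$.
So they form an $(m_{j_0},\gamma)$-stack, if we take $j_0$ large and then $\gamma$ small.

Now apply Proposition \ref{prop stage} successively for $j=j_0,j_0+1,\dots$, translating each stage in time so that it begins when the previous one ends.
This gives a smooth, properly embedded flow on $(0,T)$.
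During stage $j$ we have $T-t\ge cj^{-2}$ and $d(M_t)\le m_j^{-m_j}$.
All three claims follow when $j_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 1}]
Replace the given $\Psi$ by $\Psi(s)-\Psi(0)+e^s-1$, and take the flow of Proposition \ref{prop collapse} with $T=\epsilon=1$.
This gives the area bound, the integral bounds on $H$, the convergence as $t\nearrow1$, and the statement about $|A|$.
Let $X_0\in\Pi$, $t<0$ and $\phi\in C^1_c(\R^3)$. As $r\searrow0$,
$$\left|\int_{r^{-1}(M_{1+r^2t}-X_0)}\phi-k\int_{\{z=0\}}\phi\right|\le C_\phi\,r^{-3}\,d(M_{1+r^2t})\to0.$$
So the tangent flow at $(X_0,1)$ is the static plane with multiplicity $k$.
For $n>2$, take the product with $\R^{n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 2}]
Again we may assume $n=2$. Take $\Psi(s)=e^s-1$.
On each component of $[0,1]\setminus\cl T$, use the flow of Proposition \ref{prop collapse}, with $T$ and $\epsilon$ equal to the length of the component.
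For $t\in\cl T$, put $\mu_t=k\,\cl H^2\mres\Pi$.
The area and $\int e^{|H|}d\mu_t$ are then uniformly bounded on each period.

Let $\phi$ be a $C^1$ function on $U\times[0,1]$ with compact support, and put
\begin{align*}
E(t)&=\int\phi\,d\mu_t-k\int_\Pi\phi,\\
F(t)&=\int\left(\partial_t\phi+HD_\nu\phi-H^2\phi\right)d\mu_t-k\int_\Pi\partial_t\phi.
\end{align*}
Both functions vanish on $\cl T$, and $F$ is bounded.
On each component of $[0,1]\setminus\cl T$ we have $E'=F$, and $E$ tends to zero at both endpoints.
Summing over the components gives $E(t)=\int_0^tF$.
This is Brakke's inequality, with equality.

Since $\cl T$ is nowhere dense, every point of $\cl T\setminus\{0\}$ lies in the closure of the set of right endpoints of components.
So Proposition \ref{prop collapse}(3) gives the curvature statement at these times.
The same argument applies at $t=0$ if $0$ is not isolated in $\cl T$.

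It remains to treat the case where $0$ is isolated, so that $(0,T)$ is a component.
There we start the flow of Proposition \ref{prop collapse} differently.
For $i\ge1$, let $T_i=2^{-i}T$, and reserve the interval $[T_{i+1},T_i]$ for a block consisting of two parts.
The first part is one stage of Proposition \ref{prop stage}, with index $j_i\ge i$ so large that it takes at most half of the block.
It starts from the constant stack $u_a=a\gamma_i$.
In the second part, extend the resulting ordered graphs to $(\R/20\Z)\times S^1$, keeping them ordered and of norm at most $C_i\gamma_i$.
Add $a\gamma_i'\psi$ to the $a$th graph, with $\psi$ as above, which changes nothing in $U$, and solve \eqref{graph eqn} until time $T_i$.
The graphs stay ordered by the maximum principle.

Suppose that $C_i\gamma_i$ is much smaller than $\gamma_i'$, and that $\gamma_i'$ is small, both depending on $i$.
By Lemma \ref{lem small data}, the graphs at time $T_i$ then have norm at most $C\gamma_i'$ and gaps at least $c_i\gamma_i'$, where $c_i>0$ depends only on $T_i$.
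The same is true if the block starts from any $(m_{j_i},\gamma_i)$-stack in place of the constant one.
Choose all the indices in advance, with $j_{i-1}$ large in terms of $c_i$.
Then these graphs form an $(m_{j_{i-1}},\gamma_i')$-stack.
Next choose $\gamma_0,\gamma_1,\dots$ in this order, with $\gamma_i'=\gamma_{i-1}$ and each $\gamma_i$ as small as required.

To start infinitely many blocks consistently, note that the flow of a stage from its time $t_2$ onward depends only on $m$, $\gamma$ and the choices made in Step 3, and not on the initial stack.
So we may first fix this later portion of every block.
We then run Steps 1 and 2 of each block from the stack produced by the preceding one.
This gives a smooth, properly embedded flow on $(0,T/2]$ with $d(M_t)\to0$ as $t\searrow0$, with the integral bound on $H$, and with $|A|$ unbounded near every point of $\Pi\times\{0\}$.
In the last block, let the second part run until $T'$ instead of $T/2$, and continue with the stages $j\ge j_0$ as in Proposition \ref{prop collapse}.
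The verification of Brakke's equality is unchanged.
\end{proof}

\appendix

\section{Graphical Flows}\label{appendix}

This appendix records the two facts about \eqref{graph eqn} used in Section \ref{sect collapse}.
As before, $\|\cdot\|$ is the spatial $C^{8,1/2}$ norm.

\begin{lem}[Small data]\label{lem small data}
There are absolute constants $\epsilon_1>0$ and $C$ with the following property.
If $u_0$ is smooth on $\T\times S^1$ and $\|u_0\|\le\epsilon_1$, then \eqref{graph eqn} has a smooth solution for $t\in[0,1]$ with
$$\|u(\cdot,t)\|\le C\|u_0\|,\qquad|u(\cdot,t)-e^{t\Delta}u_0|\le C\|u_0\|^3.$$
Two such solutions satisfy $\|(u-\bar u)(\cdot,t)\|_{C^5}\le Ct^{-5/2}\sup|u_0-\bar u_0|$.
\end{lem}

\begin{proof}
Write the equation as $u_t-\Delta u=-u_iu_ju_{ij}/(1+|Du|^2)$. The right side is cubic.
Schauder estimates on the universal cover and the contraction principle give the solution and the first bound.
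Duhamel's formula gives the second.
The difference of two solutions solves a linear parabolic equation with controlled coefficients and no term of order zero.
The maximum principle and interior estimates give the last claim.
\end{proof}

Put $\Omega=(-5,5)\times S^1$, which is diffeomorphic to a planar annulus, and $\omega=(4,5)\times S^1$.
The next theorem is due to Fursikov and Imanuvilov \cite{FI96}.
For the dependence of the cost on $\tau$, see also \cite{ABGT11}.

\begin{thm}[Null controllability]\label{thm FI}
Let $0<\tau\le1$, and let $\cl P=\partial_t-a^{ij}\partial_{ij}-b^i\partial_i$ be uniformly parabolic on $\overline\Omega\times[0,\tau]$.
Assume that $a^{ij}$ is $C^2$ in space and $C^1$ in time, and that $b^i$ is bounded.
For each $v_0\in L^2(\Omega)$ there is a function $F$ supported in $\overline\omega\times[0,\tau]$, with
$$\|F\|_{L^2}\le e^{C/\tau}\|v_0\|_{L^2},$$
such that the solution of $\cl Pv=F$ with initial value $v_0$ and zero boundary values has $v(\cdot,\tau)=0$.
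The constant $C$ depends only on the parabolicity constant and the norms of the coefficients.
\end{thm}

The passage to the nonlinear equation is a standard fixed point argument.

\begin{lem}[Exact control]\label{lem control}
There is an absolute constant $C_2$ with the following property.
Let $0<\tau\le1$, and let $\bar u$ be a smooth solution of \eqref{graph eqn} on $\overline\Omega\times[0,\tau]$ with $\|\bar u(\cdot,t)\|\le1$.
Let $v_0$ be smooth on $\overline\Omega$, with $\|v_0\|_{C^5}\le e^{-C_2/\tau}$.
Then there is a smooth solution $u$ of \eqref{graph eqn} on $(-2,2)\times S^1\times[0,\tau]$ such that
$$u(\cdot,0)=\bar u(\cdot,0)+v_0,\qquad u(\cdot,\tau)=\bar u(\cdot,\tau),\qquad\|(u-\bar u)(\cdot,t)\|_{C^2}\le e^{C_2/\tau}\|v_0\|_{C^5}.$$
\end{lem}

\begin{proof}
The equation for $v=u-\bar u$ has the form
$$v_t=g^{ij}(D\bar u+Dv)v_{ij}+b^i(D\bar u,D^2\bar u,Dv)v_i$$
with smooth functions $b^i$.
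Let $\cl K$ be the closed unit ball of the parabolic H\"older space $C^{4,1/2}$ on $[-3,3]\times S^1\times[0,\tau]$.
It is compact and convex in the uniform topology.
Take a cutoff $\chi(x)$ supported in $|x|<3$ and equal to $1$ on $|x|\le2$.
For $w\in\cl K$, let $\cl P_w$ be the linear operator on $\Omega$ obtained by replacing $Dv$ with $\chi Dw$ in the coefficients.
Theorem \ref{thm FI} applies to all the $\cl P_w$ with one constant.
Let $\cl S(w)$ be the set of restrictions to $|x|\le3$ of all the solutions $v$ described in that theorem.
This set is nonempty and convex.

The energy inequality gives $\sup_t\|v\|_{L^2}\le e^{C/\tau}\|v_0\|_{L^2}$.
The control vanishes on $|x|<4$.
So local estimates up to the initial time \cite{LSU68} bound the $C^{4,1/2}$ norm of $v$ on $|x|\le3$ by $e^{C_2/\tau}\|v_0\|_{C^5}\le1$.
Thus $\cl S(w)\subset\cl K$.
If $w_j\to w$ in $\cl K$, then the coefficients converge in $C^1$, and any corresponding controls and solutions subconverge weakly.
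Hence $\cl S$ has closed graph.
By the Kakutani--Fan fixed point theorem, there is $v\in\cl S(v)$.
Then $u=\bar u+v$ solves \eqref{graph eqn} on $|x|<2$, and it is smooth by Schauder theory.
\end{proof}

\end{document}
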